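# Moduli spaces of surfaces with prescribed connected components

Claude

*Autonomous unpublished manuscript*

**Abstract**

Let $I$ be any nonempty finite set with a continuous action of $\mathrm{Gal}(\bar{\mathbb Q}/\mathbb Q)$. We construct infinitely many topological types of aspherical surfaces $S$ of general type with two properties.

1) The fundamental group and the Euler number determine the differentiable type of $S$ among all compact complex surfaces.

2) The moduli space of the surfaces with these invariants is defined over $\mathbb Q$, and its connected components form the Galois set $I$.

It follows that:

i) every positive integer is the exact number of complex structures on some closed $4$-manifold;

ii) every nontrivial element of the absolute Galois group, and not only complex conjugation, produces a counterexample to DEF = DIFF.

The components can be chosen to be points, or to be of general type. The surfaces are free quotients of Kodaira fibrations.

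## 1. Introduction

For a compact complex surface $S$, let $M(S)$ be the set of isomorphism classes of compact complex surfaces $S'$ with $\pi_1(S')\cong\pi_1(S)$ and $e(S')=e(S)$. In the cases considered here all these surfaces have ample canonical bundle. Then $M(S)$ is a finite union of connected components of the moduli space of surfaces of general type, and we give it the reduced structure. It contains the spaces $M^{\rm diff}_S\subset M^{\rm top}_S$ of surfaces orientedly diffeomorphic, respectively homeomorphic, to $S$.

Catanese ([Cat1], [Cat2, Theorem 1.3]) proved that if $S$ is isogenous to a product, then every surface in $M(S)$ is diffeomorphic to $S$, and $M^{\rm top}_S$ has either one connected component or two complex conjugate ones. He also gave infinitely many examples with two components, almost all of general type. Kharlamov and Kulikov [K-K] found rigid ball quotients whose moduli space has two components.

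Later work went in two directions. Manetti [Man], and Catanese and Wajnryb [C-W], showed that a differentiable type can contain arbitrarily many deformation types. These are lower bounds, and the whole moduli space is not determined. Bauer, Catanese and Grunewald [BCG], and González-Diez and Jaikin-Zapirain [G-J], showed that $\mathrm{Gal}(\bar{\mathbb Q}/\mathbb Q)$ acts faithfully on deformation types. Their surfaces are isogenous to a product, so at most two conjugate components have the same oriented topological type.

We show that the first conclusion of Catanese's theorem is compatible with any number of components and any Galois action on them.

**Theorem 1.1.** *Let $A$ be a finite product of number fields, of degree $N\ge1$ over $\mathbb Q$. Let $I=\mathrm{Hom}(A,\mathbb C)$, and let $d\ge0$ be an integer. There are aspherical surfaces $S$ with ample canonical bundle, with infinitely many different fundamental groups, such that:*

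1) *Any two surfaces in $M(S)$ are related by a diffeomorphism preserving the orientation and the canonical class. In particular $M(S)=M^{\rm top}_S=M^{\rm diff}_S$.*

2) *$M(S)$ has exactly $N$ connected components $M_i$, $i\in I$, and $M_i^\sigma=M_{\sigma\circ i}$ for all $\sigma\in\mathrm{Aut}(\mathbb C)$.*

3) *Each $M_i$ is irreducible of dimension $2d$, and it is of general type if $d>0$.*

4) *If $d=0$, then $M_i$ consists of one rigid surface, which is defined over the field $i(A)$.*

Every nonempty finite continuous Galois set has the form $\mathrm{Hom}(A,\mathbb C)$. So 2) covers all conceivable cases for a moduli space defined over $\mathbb Q$.

**Corollary 1.2.**

1) *For all $a,b\ge0$, not both zero, there is a closed $4$-manifold with exactly $a+2b$ complex structures up to isomorphism. Of these, $a$ admit a real structure and the others form $b$ conjugate pairs.*

2) *For every $\sigma\ne1$ in $\mathrm{Gal}(\bar{\mathbb Q}/\mathbb Q)$ there is a surface $S$ such that $S^\sigma$ is diffeomorphic to $S$, preserving the canonical class, but is not deformation equivalent to $S$.*

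3) *There are surfaces $S$ such that $M(S)$ has no real points, although an orientation-preserving self-diffeomorphism of $S$ sends $K_S$ to $-K_S$.*

*Remark 1.3.* In [Cat2] the two components are separated precisely because a self-diffeomorphism as in 3) does not exist. Our components cannot be separated in this way.

The bound of two components also holds for standard double étale Kodaira fibrations (Catanese and Rollenske [C-R]; see [Cat3, §1.5] for the question in general). Our fibrations have multiple fibres, and we make no claim about Kodaira fibrations in the strict sense.

Here is the idea of the construction. We take a rigid orbifold surface $\mathcal Z$ and a pencil of curves on it. The base conditions of the pencil, and tangency to the orbifold divisor, can be read off the fundamental group. The tangent members are indexed by $I$. We arrange that their points of tangency lie very close together, and this makes the $N$ curves homotopic. A family of curves over $\mathcal Z$ then turns these curves into surfaces.

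Several ingredients come from elsewhere. The function $\beta$ below is Belyi's [Bel]. Root stacks were used to impose tangency by Cadman [Cad]. The family of curves is an iteration of the Kodaira–Parshin construction, made rigid by a triangle curve as in [Cat2] and [C-R].

## 2. A pencil of orbifold curves

Complex orbifolds are smooth Deligne–Mumford stacks, and $\pi_1$ denotes the orbifold fundamental group. We write $\mathbb H$ for the upper half plane. Fuchsian groups are always cocompact. The *standard generator* at a cone point of order $k$ is the rotation by $2\pi/k$.

For $\theta\in A$ put $\theta_i=i(\theta)$, $P(x)=\prod_i(x-\theta_i)$ and $Q(x)=\int_0^xP$. Choose $\theta$ so that the $\theta_i$ are distinct and nonzero and the $Q(\theta_i)$ are distinct. This is possible because these conditions are Zariski open in $A\otimes\mathbb C=\mathbb C^N$, and they hold for $x^N-1$. Multiplying $P$ and $Q$ by a positive rational number, we may assume $P(0)\in\{-1,3\}$.

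Let $L$ be a large positive integer with $P(Lx)-P(0)\in4\mathbb Z[x]$. Put $r=N+2$ and $m_j=(-1)^{r-j}\binom{r-1}{j-1}$ for $1\le j\le r$. Define three functions in $\mathbb Q(x)$:
$$\beta=\prod_{j=1}^r(x-j)^{m_j},\qquad \varphi=\prod_{j=1}^r(1-x/j)^{-m_jP(Lj)},\qquad \psi=\beta\varphi .$$
By partial fractions,
$$\frac{d\beta}{\beta}=\frac{(r-1)!\,dx}{\prod_j(x-j)},\qquad \frac{d\varphi}{\varphi}=-P(Lx)\frac{d\beta}{\beta},\qquad \frac{d\psi}{\psi}=(1-P(Lx))\frac{d\beta}{\beta}.\tag{1}$$
Thus $\beta$ is ramified at most at $1,\dots,r$ and at $\infty$, where it has value $1$ and index $r-1$. Integrating the first form from $-\infty$ to $0$ gives $|\beta(0)|\ne1$.

The order of $\psi$ at $j$ is $-\kappa_jm_j$, where $\kappa_j=P(Lj)-1\equiv2\pmod4$. Put
$$k_j=2\kappa_j+1\quad\text{if } m_j>0,\qquad k_j=\kappa_j/2+1\quad\text{if } m_j<0 .$$
The former are odd and the latter are even. For large $L$ the $\kappa_j$ are large, positive and increasing in $j$. Hence the $k_j$ are distinct and greater than $3$.

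Finally, put $t_i=\varphi(\theta_i/L)\in i(A)$.

**Lemma 2.1.** *There are constants $\rho,\rho'$ such that, for all large $L$, the discs $U=\{|x|\le\rho/L\}$ and $V=\{|t-1|<\rho'/L\}$ have the following properties.*

a) *The $t_i$ are distinct, lie in $V$, and are the only critical values of $\varphi$ in $\mathbb C^*$. For $t\in V$, the function $\varphi-t$ has $N+1$ zeros inside $U$, counted with multiplicity, none on $\partial U$, and only simple zeros outside $U$. For $t=t_i$, one zero is double and the others are simple.*

b) *$\varphi$ and $\psi$ are unramified on $\beta^{-1}(1)$. The disc $V$ contains no critical value of $\psi$, and it is disjoint from $\psi(U)$ and from $\varphi(\beta^{-1}(1))$.*

c) *For every $t\in\mathbb C^*$, the function $\psi-t$ has a simple zero outside $\beta^{-1}(1)$.*

*Proof.* Since $\deg P=r-2$, the last two forms in (1) are regular and nonzero at $\infty$. So, away from $1,\dots,r$, the critical points of $\varphi$ are the $\theta_i/L$, and those of $\psi$ are the points $\xi/L$ with $P(\xi)=1$.

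From (1) and $\varphi(0)=1$ we get, locally uniformly in $\xi$,
$$L\,(\varphi(\xi/L)-1)\longrightarrow cQ(\xi),\qquad c=(-1)^{r+1}/r .$$
Choose $\rho'>\max|cQ(\theta_i)|$, and then $\rho$ such that $|cQ(\xi)|>2\rho'$ for $|\xi|\ge\rho$. Rouché's theorem gives a).

The critical points just listed tend to $0\notin\beta^{-1}(1)$. The values of $\psi$ at these points, and on $U$, tend to $\beta(0)\ne1$. Next let $a\in\beta^{-1}(1)$, possibly $a=\infty$. By the definition of $\varphi$, the number $\log|\varphi(a)|$ is a polynomial in $L$. Its constant term is
$$-P(0)\log|\beta(a)/\beta(0)|=P(0)\log|\beta(0)|\ne0 .$$
Hence it stays away from $0$ for large $L$. This proves b).

The multiple zeros of $\psi-t$ have total multiplicity at most $2N$, whereas $\deg\psi\to\infty$ with $L$. This proves c). ∎

Choose $\eta>0$ such that $\beta(x)(1+h)\ne0,1,\infty$ for $|x|<\eta$ and $|h|<\eta$. We now fix $L$, so large that moreover $\rho/L<\eta$, that $|\varphi(x)/t-1|<\eta$ on $U\times V$, and that $\deg\psi\ge4$.

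Let $n>2d+1$ be a common multiple of $24$, of $2(r-1)$ and of all the $2|m_j|k_j$. Consider the smooth projective curves
$$C_0:\ v^n=u(1-u),\qquad\qquad C:\ w^n=\beta(x)(1-\beta(x)).$$
The second is connected because $m_r=1$. The group $G=\mu_n$ acts on both, multiplying $v$ and $w$.

The curve $C_0$ is a triangle curve, with branching orders $n,n,n/2$ over $u=0,1,\infty$. The ramification indices of $\beta$ divide $n/2$. Therefore the equivariant map $C\to C_0$ given by $u=\beta(x)$, $v=w$ is étale. Let $D\subset C\times C_0$ be its graph.

**Definition 2.2.** $\mathcal Z$ is the orbifold obtained from $[(C\times C_0)/G]$ by giving the divisor $[D/G]$ the order $3$. It is defined over $\mathbb Q$.

The projection $\mathcal Z\to[C/G]$ is a smooth family whose fibres are copies of $C_0$ with one cone point of order $3$. With $\Lambda=\pi_1(\mathcal Z)$, we get an exact sequence
$$1\to\Phi\to\Lambda\to\pi_1[C/G]\to1,$$
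where $\Phi$ is Fuchsian. The universal cover $\tilde{\mathcal Z}$ is a manifold, fibred in discs over $\mathbb H$.

For $t\in\mathbb C^*$, let $B_t$ be the normalization of the curve $\{tu=\psi(x)\}\subset C\times C_0$. It has a $G$-action and equivariant projections $p_1:B_t\to C$ and $p_2:B_t\to C_0$.

**Lemma 2.3.** *Let $t\in\mathbb C^*$.*

a) *$B_t$ is connected, and $\deg p_1=n$.*

b) *A point $b\in B_t$ over $x=j$ has stabilizer $\mu_{k_j}$ and does not map to $D$. The local degrees of $p_1$ and $p_2$ at $b$ are $1$ and $k_j-1$.*

c) *If the pull-back of $D$ to $B_t$ has a multiple point, then $t$ is one of the $t_i$.*

*Proof.* Put $R=\psi/t$. Then $B_t$ is the covering $v^n=R(1-R)$ of $C$. By Lemma 2.1 c) it is totally ramified somewhere, whence a).

At $j$, the functions $\beta(1-\beta)$ and $R(1-R)$ have orders $m_j$ and $-2\kappa_jm_j$ if $m_j>0$. They have orders $2m_j$ and $-\kappa_jm_j$ if $m_j<0$. In both cases $y=vw^{k_j-1}$ is a unit at $b$.

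Since $y^n$ is a function on $C$, the map $p_1$ is unramified at $b$, and $y$ separates the points of the fibre of $p_1$ through $b$. The group $\mu_{k_j}$ fixes $p_1(b)$, by the choice of $n$, and $\lambda\in G$ multiplies $y$ by $\lambda^{k_j}$. This determines the stabilizer. For the appropriate sign, $w^{\pm1}$ is a local parameter at $p_1(b)$ and $v^{\mp1}$ is one at $p_2(b)$. This gives the local degree of $p_2$, and shows that $b$ does not map to $D$.

For c), let $b$ map to $D$ and put $a=x(b)$, so that $\varphi(a)=t$. If $\beta(a)\ne1$, the multiplicity in question is $\mathrm{ord}_a(\varphi-t)$, and Lemma 2.1 a) applies.

If $\beta(a)=1$, then $1-R$ and $R-\beta$ have simple zeros at $a$, by Lemma 2.1 b). The first fact implies that $v$ is a local parameter at $b$, since $B_t\to\mathbb P^1$ is Galois with group of exponent $n$. The second implies that $(w/v)^n=\beta(1-\beta)/(R(1-R))$ does not take the value $1$ at $b$. So the local equation $v-w$ of $D$ has a simple zero at $b$. ∎

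Let $\mathcal B_t\to\mathcal Z$ be the normalization of the corresponding curve in $\mathcal Z$. It is defined over $\mathbb Q(t)$ and is injective on local groups. Its underlying curve $\bar B_t=B_t/G$ is a cyclic covering of degree $n$ of the $x$-line, with function field $\mathbb C(x,v/w)$.

A point of $C\times C_0$ can have a nontrivial stabilizer only if both $\beta(x)$ and $u$ lie in $\{0,1,\infty\}$. For $t\in V$, the case $\beta(x)=u=1$ does not occur on $B_t$, by Lemma 2.1 b). So for $t\in V$ the cone points of $\mathcal B_t$ are exactly:

- all the points over $x=j$, of order $k_j$, for $1\le j\le r$;
- one point of order $3$ over each zero of $\varphi-t$, namely the point where $v/w=1$.

**Definition 2.4.** Write $\mathcal B_i=\mathcal B_{t_i}$, and similarly $B_i$ and $\bar B_i$. If $\Sigma$ is a finite set of ordinary points of $\mathcal B_i$, let $\mathcal B_i(\Sigma)$ be obtained by making them cone points of order $2$. It maps to $\mathcal Z$ through $\mathcal B_i$.

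The set $\Sigma$ is needed only for $d>0$. We now prove that the $N$ curves $\mathcal B_i$ are distinct, that they are homotopic, and that their homotopy class contains no other curve.

**Proposition 2.5.** *If there is an isomorphism of orbifolds $\mathcal B_i\to\mathcal B_{i'}$, then $i=i'$ and it is the identity.*

*Proof.* The cone orders show that the isomorphism preserves each of the sets $x^{-1}(j)$. Both maps $x$ are Galois of degree $n$, so it preserves these fibres as divisors. Hence it preserves $(x-1)/(x-2)$ up to a constant, and the fibre $x=3$ shows that the constant is $1$.

Thus $x$ is preserved. The points of order $3$ now give $\varphi^{-1}(t_i)=\varphi^{-1}(t_{i'})$, so $i=i'$. The isomorphism is then a covering transformation which fixes the points of order $3$. These are unramified, so it is the identity. ∎

**Proposition 2.6.** *Let $i,i'\in I$. There is a $C^\infty$ family of compact oriented $2$-orbifolds with maps to $\mathcal Z$, injective on local groups, which joins $\mathcal B_i\to\mathcal Z$ to $\mathcal B_{i'}\to\mathcal Z$.*

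*Proof.* I. Choose a smooth path $t(s)$, $0\le s\le1$, from $t_i$ to $t_{i'}$ in $V$, constant near its ends. For $t\in V$ consider the four sets
$$\{1,\dots,r\},\qquad\beta^{-1}(1),\qquad\psi^{-1}(t),\qquad\varphi^{-1}(t)\setminus U .$$
By Lemma 2.1 they are pairwise disjoint and lie outside $U$, and their points move without collisions as $t$ varies. They contain all branch points of $\bar B_t\to\mathbb P^1$, and the images of all cone points outside $U$. Hence the parts of the $\mathcal B_{t(s)}$ over the complement of the interior of $U$ form a family of the required kind.

II. Put $h=u/\beta(x)-1$. The part of $\mathcal Z$ over $\{x\in U,\ |h|<\eta\}$ consists of $n$ copies of this set. Exactly one copy, call it $\mathcal U$, has an orbifold structure, namely order $3$ along $h=0$. In each copy $\mathcal B_t$ is the graph of $h=\varphi/t-1$. We keep these graphs in the other $n-1$ copies and modify the one in $\mathcal U$.

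III. Consider the monic polynomials with one double root and $N-1$ simple roots, all inside $U$. They form a connected manifold. Choose in it a smooth path $W_s$, constant near its ends, such that $W_0$ and $W_1$ have the same zeros in $U$ as $\varphi-t_i$ and $\varphi-t_{i'}$ respectively.

The function $(\varphi(x)/t(s)-1)/W_s(x)$ is smooth and nowhere zero near the boundary of the cylinder $U\times[0,1]$. That boundary is a sphere, so the function has a logarithm $g$ near it. Extend $g$ smoothly to the cylinder and put $h_s=W_se^{g}$. After subtracting from $g$ a large nonnegative function with compact support in the interior, we have $|h_s|<\eta$.

Give $U$ a cone point of order $3$ at each root of $W_s$. Near a root $x_0$ of multiplicity $e\in\{1,2\}$, use the chart $x-x_0=\tau^3$. There $h_s$ has a cube root of the form $\tau^e$ times a smooth unit. So the graph of $h_s$ lifts to a smooth map to $\mathcal U$, injective on local groups. It agrees with $\mathcal B_{t(s)}$ near $\partial U$, and on all of $U$ for $s=0,1$. ∎

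**Proposition 2.7.** *Let $f:\mathcal B_i(\Sigma)\to\mathcal Z$ be the natural map, and let $\Delta=\pi_1(\mathcal B_i(\Sigma))$. Suppose that we are given a second action of $\Delta$ on $\mathbb H$ as a Fuchsian group, with quotient orbifold $\mathcal B'$, and a holomorphic map $\mathbb H\to\tilde{\mathcal Z}$ which is equivariant for this action and $f_*:\Delta\to\Lambda$. Then the induced map $f':\mathcal B'\to\mathcal Z$ is isomorphic to $\mathcal B_{i'}(\Sigma')\to\mathcal Z$ for some $i'\in I$ and some $\Sigma'$.*

*Proof.* Let $\Delta_G$ be the kernel of $\Delta\to\Lambda\to G$. The Riemann surface $\mathbb H/\Delta_G$ is $B_i$ for the first action. Call it $B'$ for the second. The map $f'$ gives equivariant holomorphic maps $p_1':B'\to C$ and $p_2':B'\to C_0$.

The two actions of $\Delta$ are topologically conjugate [Mac]. This gives a $G$-equivariant homeomorphism $b\mapsto b'$ from $B_i$ to $B'$, under which $p_\nu$ and $p_\nu'$ induce the same map on fundamental groups for $\nu=1,2$. They are therefore homotopic. Holomorphic maps have nonnegative degree, so the homeomorphism preserves orientation, and $\deg p_\nu'=\deg p_\nu$.

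*Step I. $B'=B_t$ for some $t\in\mathbb C^*$.*

Let $b\in B_i$ lie over $x=j$, and let $\delta\in\Delta$ be a corresponding standard generator. On the universal cover $\mathbb H\times\mathbb H$ of $C\times C_0$, the element $\delta$ acts by a nontrivial rotation in each factor. So it has only one fixed point there, whence $p_\nu'(b')=p_\nu(b)$.

The element $\delta$ rotates the tangent lines at $b$ and at $b'$ by $2\pi/k_j$. By Lemma 2.3 b), it rotates the tangent line at $p_2(b)$ by $-2\pi/k_j$. Hence the local degree of $p_2'$ at $b'$ is congruent to $-1$ modulo $k_j$, and is at least $k_j-1$. The local degree of $p_1'$ at $b'$ is of course at least $1$.

The points $b$ exhaust the fibres of $p_1$ over the zeros and poles of $\psi$, and the fibres of $p_2$ over the zeros and poles of $u$. The global degrees agree. Hence the above inequalities are equalities, and the points $b'$ exhaust the corresponding fibres of $p_1'$ and $p_2'$.

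It follows that $\psi\circ p_1'$ and $u\circ p_2'$ have the same divisor, since this is true on $B_i$. Their ratio is a constant $t$. So $B'$ maps to $B_t$, and the degree is one by Lemma 2.3 a).

*Step II. $t=t_{i'}$ for some $i'$.*

Let $\delta$ now be the standard generator at the cone point of $\mathcal B_i$ over the double zero of $\varphi-t_i$. Then $f_*\delta=\gamma^2$, where $\gamma\in\Phi$ rotates each disc of $\tilde{\mathcal Z}\to\mathbb H$ by $2\pi/3$ about a point lying over $D$.

The lift of $f'$ sends the fixed point of $\delta$ to a fixed point of $\gamma$. Near the latter, let $z$ be a cube root of a local equation of $D$. By equivariance, the pull-back of $z$ to $\mathbb H$ vanishes to an order congruent to $2$ modulo $3$. The map $\mathbb H\to B'$ has local degree $3$ there, so this order is the multiplicity of $D$ at the corresponding point of $B'$. Now apply Lemma 2.3 c).

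*Step III. The cone points.*

We have shown that $f'$ factors through a map $\mathcal B'\to\mathcal B_{i'}$ which is an isomorphism of underlying curves. Such a map is surjective on local groups. The homomorphism $f_*$ is injective on the local groups of order at least $3$ and trivial on those of order $2$. The local groups of $\mathcal B_{i'}$ inject into $\Lambda$. Hence $\mathcal B'=\mathcal B_{i'}(\Sigma')$, where $\Sigma'$ is the set of cone points of order $2$. ∎

## 3. From curves to surfaces

We need a family of curves over $\mathcal Z$ which is defined over $\mathbb Q$ and whose total space is a manifold. We cannot afford a base change, because the local groups of $\mathcal Z$ were essential in Proposition 2.7.

Fix a prime $p\equiv-1\pmod n$, and let $\mathfrak A_p$ be the alternating group. For a finitely generated group $E$, let $E^*$ be the intersection of the kernels of all epimorphisms $E\to\mathfrak A_p$. Then $E/E^*$ is a finite power of $\mathfrak A_p$, and the closure of $E^*$ is characteristic in the profinite completion $\hat E$. We shall use the following fact twice.

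$(*)$ *If $E$ is a Fuchsian group of genus at least $2$, and $c$ is a standard generator of order at most $p-2$, then some epimorphism $E\to\mathfrak A_p$ is injective on $\langle c\rangle$.*

Indeed, send $c$ to an element of the same order, and the first pair of hyperbolic generators to generators of $\mathfrak A_p$. Send all other generators, except the second hyperbolic pair, to $1$. The second pair can then be chosen to satisfy the long relation, because every element of $\mathfrak A_p$ is a commutator [Ore].

Fuchsian groups, and extensions of one by another, are good in the sense of [Ser, I.2.6]. So the homotopy exact sequences of the families below remain exact for étale fundamental groups, over $\mathbb C$ and hence over $\mathbb Q$.

The first projection $\mathcal Z\times_{[C/G]}\mathcal Z\to\mathcal Z$ has the diagonal as a section. The étale fundamental group over $\mathbb Q$ of its source is therefore $\hat\Phi\rtimes\pi_1^{\rm et}(\mathcal Z_{\mathbb Q})$. The subgroup $\widehat{\Phi^*}\rtimes\pi_1^{\rm et}(\mathcal Z_{\mathbb Q})$ defines a finite étale covering $\mathcal Y$, to which the section lifts. By $(*)$, the group $\Phi^*$ is torsion free. So $\mathcal Y\to\mathcal Z$ is a family of smooth curves with a section.

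Let $\mathcal W\to\mathcal Z$ be obtained from $\mathcal Y$ by giving this section the order $3$. Write its homotopy sequence as
$$1\to\Psi\to\Omega\to\Lambda\to1 .$$
The group $\pi_1^{\rm et}(\mathcal W_{\mathbb Q})$ acts by conjugation on the set of Sylow $p$-subgroups of $\Psi/\Psi^*$. Let $X_0\to\mathcal W$ be the associated finite étale covering, which is defined over $\mathbb Q$. By Sylow's theorem $\Psi$ acts transitively, so the fibres of $X_0\to\mathcal Z$ are connected.

**Lemma 3.1.** *$X_0$ is a manifold.*

*Proof.* The universal cover of $\mathcal W$ is a manifold, fibred in discs over $\tilde{\mathcal Z}$. So it suffices to show that an element $\alpha\in\Omega$ of prime order $\ell$ normalizes no Sylow $p$-subgroup of $\Psi/\Psi^*$.

I. The element $\alpha$ fixes a point of $\mathbb H$, and then a point $z\in\tilde{\mathcal Z}$ above it. So it acts on the disc over $z$, which is the universal cover of the fibre of $\mathcal W$. There are three possibilities:

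- the image $g$ of $\alpha$ in $G$ is nontrivial;
- $g=1$, and the image of $\alpha$ in $\Lambda$ is a nontrivial element of $\Phi$;
- $\alpha\in\Psi$.

In each case $\ell$ divides $n$. In each case $\alpha$ also acts nontrivially on the disc over $z$. In the first two this holds because that disc maps equivariantly onto $C_0$, and onto the disc of $\tilde{\mathcal Z}\to\mathbb H$ through $z$.

II. The same applies to all elements of prime order of $E=\langle\Psi,\alpha\rangle$. Hence $E$ acts faithfully on the disc over $z$, as a Fuchsian group. Its cone orders divide $3\ell$. Since $24\mid n$, we have $n/\ell\ge8$, and so $3\ell\le p-2$. The quotient of the disc by $E$ dominates the curve $C_0/\mu_\ell$, whose genus is $\lfloor(n/\ell-1)/2\rfloor\ge2$.

By $(*)$ there is an epimorphism $\chi:E\to\mathfrak A_p$ with $\chi(\alpha)\ne1$. As $E/\Psi$ is cyclic, $\chi(\Psi)=\mathfrak A_p$.

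III. If $\alpha$ normalized a Sylow $p$-subgroup of $\Psi/\Psi^*$, then $\chi(\alpha)$ would normalize one of $\mathfrak A_p$. Then $\ell$ would divide $p(p-1)/2$. This is impossible, since $p\equiv-1$ both modulo $\ell$ and modulo $4$. ∎

For $d>0$ we also need an involution. Adjoining $\sqrt u$ gives a connected étale double covering of $C_0$. Letting $G$ fix $\sqrt u$, we get an étale double covering of $[C_0/G]$, defined over $\mathbb Q$. Let $X\to X_0$ be its pull-back through the second factor of $\mathcal Z\times_{[C/G]}\mathcal Z$, and let $\iota$ be the covering involution.

The groups $\Phi/\Phi^*$ and $\Psi/\Psi^*$ are perfect. So the character of this double covering is nontrivial on $\Phi^*$, hence on $\Psi$, hence on $\Psi^*$. The fibre group of $X_0\to\mathcal Z$ contains $\Psi^*$. Therefore $X\to\mathcal Z$ is again a family of smooth connected curves. We call its fibre group $\Xi\subset\Psi$.

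**Definition 3.2.** Let $i\in I$, and let $\Sigma$ be a set of $2d$ ordinary points of $\mathcal B_i$. Let $\varepsilon$ be a double covering of $\bar B_i$ branched exactly on $\Sigma$, which we require to be trivial if $d=0$. View $\varepsilon$ as a character $\Delta=\pi_1(\mathcal B_i(\Sigma))\to\mathbb Z/2$. We set
$$S(i,\Sigma,\varepsilon)=(\mathbb H\times_{\mathcal Z}X)/\Delta ,$$
where $\delta\in\Delta$ acts by its natural action composed with $\iota^{\varepsilon(\delta)}$.

This action is free. Indeed, if $\delta\ne1$ has a fixed point, then $f_*\delta=1$ by Lemma 3.1. So $\delta$ is a standard generator at a point of $\Sigma$. But then it acts on the fibre as $\iota$, which has no fixed points.

Thus $S=S(i,\Sigma,\varepsilon)$ is a smooth compact surface, with an exact sequence
$$1\to\Xi\to\pi_1(S)\to\Delta\to1 .$$
A finite étale covering of $S$ is a smooth fibration with base and fibres of genus at least $2$. So $S$ is aspherical and $K_S$ is ample. For $d=0$ the surface is simply $\mathcal B_i\times_{\mathcal Z}X$.

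Write $\mathcal T(E)$ for the Teichmüller space of a Fuchsian group $E$. We recall the results which allow us to recognize our surfaces.

**(A)** ([Kot], [Hil].) Let $Y$ be a compact complex surface. Suppose that $\pi_1(Y)$ is an extension of a surface group of genus $b\ge2$ by one of genus $g\ge2$, and that $e(Y)=4(b-1)(g-1)$. Then the extension is induced by a smooth holomorphic fibration of $Y$ over a curve of genus $b$.

**(B)** (The rigidity theorem of [I-S].) Let $\Delta_1$ and $E$ be torsion free Fuchsian groups. Two nonconstant holomorphic maps $\mathbb H\to\mathcal T(E)$ coincide if they are equivariant for the same homomorphism $\Delta_1\to\mathrm{Out}^+(E)$.

**(C)** (See [Ber].) The space $\mathcal T(E)$ is a bounded domain, and equals the Teichmüller space of the underlying curve with its cone points marked. A subgroup $E'\subset E$ of finite index gives an embedding $\mathcal T(E)\subset\mathcal T(E')$. If $E'$ is normal, the image is the fixed locus of $E/E'$. Finally, $\mathcal T_{g,1}$ is the universal cover of the universal curve over $\mathcal T_g$.

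So we have inclusions and forgetful maps
$$\mathcal T(\Xi)\supset\mathcal T(\Psi)\longrightarrow\mathcal T(\Phi^*)\supset\mathcal T(\Phi)\longrightarrow\mathcal T(\pi_1C_0).\tag{2}$$
Since $C\to C_0$ is étale, the last statement of (C) identifies the universal cover of $C$ with the fibre of $\mathcal T(\Phi)$ over $[C_0]$. Applied once more, it identifies $\tilde{\mathcal Z}$ with the inverse image of this fibre in $\mathcal T(\Psi)$.

By construction, the resulting embedding $\tilde{\mathcal Z}\subset\mathcal T(\Xi)$ is the classifying map of $X\to\mathcal Z$. It is equivariant for the monodromy $\Lambda\times\langle\iota\rangle\to\mathrm{Out}^+(\Xi)$, and $\iota$ acts trivially on $\mathcal T(\Psi)$.

The classifying map $\mathbb H\to\tilde{\mathcal Z}$ of $S$ is nonconstant, and so is its projection to $\mathcal T(\Phi^*)$. A bounded domain contains no compact curves. Hence *the images of $\Delta$ in $\mathrm{Out}(\Xi)$ and in $\mathrm{Out}(\Phi^*)$ are infinite.* In particular, $S$ is a free quotient of a Kodaira fibration.

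**Lemma 3.3.** *Let $E'\subset E$ and $\Delta$ be Fuchsian groups. Let $m:\Delta\to\mathrm{Out}^+(E')$ have infinite image, and suppose that each $m(\delta)$ is represented by an automorphism which extends to $E$. Then every $m$-equivariant holomorphic map $\mu:\mathbb H\to\mathcal T(E')$ takes values in $\mathcal T(E)$.*

*Proof.* The map $\mu$ is not constant, since points of $\mathcal T(E')$ have finite stabilizers. Choose a torsion free subgroup $E''\subset E'$ of finite index which is characteristic in $E$.

Let $\Gamma'$ be the group of pairs $(\delta,a)\in\Delta\times\mathrm{Aut}(E')$ with $[a]=m(\delta)$. Each such $a$ extends uniquely to $E$. The group $\Gamma'/E''$ is an extension of $\Delta$ by a finite group. Such an extension splits over some torsion free subgroup $\Delta_1\subset\Delta$ of finite index, since $\Delta$ is good. Shrinking $\Delta_1$, we may assume that it acts trivially on $E/E''$.

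The actions of $\Delta_1$ and $E/E''$ on $\mathcal T(E'')$ now commute. By (B), we have $a\circ\mu=\mu$ for every $a\in E/E''$. We conclude by (C). ∎

**Proposition 3.4.** *Let $S=S(i,\Sigma,\varepsilon)$ and $S'\in M(S)$. Then $S'$ or its complex conjugate is one of the surfaces of Definition 3.2.*

*Proof.* Identify $\pi_1(S')$ with $\pi_1(S)$.

*Step I. $S'$ is fibred over an orbifold with group $\Delta$.*

Take a torsion free normal subgroup $\Delta_0\subset\Delta$ of finite index, and let $Y\to S'$ be the corresponding Galois covering. By (A), the surface $Y$ has a smooth fibration with fibre group $\Xi$ and base group $\Delta_0$.

Since $\Xi$ is normal in $\pi_1(S')$, the image of a fibre under a covering transformation maps to the base trivially on $\pi_1$. It is therefore a fibre. So $\Delta$ acts holomorphically on the universal cover $\mathbb H$ of the base, extending the action of $\Delta_0$. This action is faithful, because $\Delta$ has no nontrivial finite normal subgroup.

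Thus $S'$ is the quotient by $\Delta$ of a family of curves over $\mathbb H$, with the same monodromy as $S$. After conjugating $S'$ if necessary, the orientations of the fibres agree. We then have an equivariant holomorphic classifying map $\mu:\mathbb H\to\mathcal T(\Xi)$.

*Step II. $\mu$ takes values in $\tilde{\mathcal Z}$.*

We follow (2) from left to right. The monodromy is given by conjugation with elements of $\Omega$, so it extends to $\Psi$. By Lemma 3.3, the map $\mu$ takes values in $\mathcal T(\Psi)$.

The monodromy of the projection of $\mu$ to $\mathcal T(\Phi^*)$ is given by conjugation with elements of $\Lambda$, so it extends to $\Phi$. By Lemma 3.3 again, this projection takes values in $\mathcal T(\Phi)$.

The further projection to $\mathcal T(\pi_1C_0)$ is equivariant for $\Delta\to G$, which is surjective since $B_i$ is connected. This projection is therefore constant, and its value is fixed by $G$. As $C_0$ is a triangle curve, the only such point is $[C_0]$.

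*Step III. Conclusion.*

Proposition 2.7 applies to $\mu$. It identifies the base orbifold of $S'$, together with its map to $\mathcal Z$, with some $\mathcal B_{i'}(\Sigma')$. Among the standard generators, $\varepsilon$ is nontrivial exactly on those of order $2$. So it defines a double covering $\varepsilon'$ of $\bar B_{i'}$ branched exactly on $\Sigma'$, and trivial if $d=0$.

A family of curves over an orbifold is determined by its classifying map and its monodromy. Hence $S'\cong S(i',\Sigma',\varepsilon')$. ∎

It remains to see that the fibration is intrinsic. The group-theoretic argument is that of Johnson [Joh].

**Lemma 3.5.** *If $S(i,\Sigma,\varepsilon)\cong S(i',\Sigma',\varepsilon')$, then $i=i'$ and $\Sigma=\Sigma'$.*

*Proof.* There is nothing to prove if $N=1$ and $d=0$. In all other cases the monodromy $\Delta\to\mathrm{Out}(\Xi)$ is not injective, because two different local groups have the same image in $\Lambda\times\langle\iota\rangle$. If $d>0$, take two points of $\Sigma$. If $d=0$ and $N\ge2$, take two of the $N$ cone points of the disc which maps into $\mathcal U$, and note that $\pi_1(\mathcal U)=\mathbb Z/3$.

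Identify the two surfaces, and let $\Xi_1,\Xi_2$ be the two fibre groups in their fundamental group $\Gamma$. The centralizer $K$ of $\Xi_2$ is isomorphic to the kernel of the second monodromy. So it is a nontrivial normal subgroup of $\Gamma$.

Recall that in a Fuchsian group, a nontrivial finitely generated normal subgroup has finite index, and two nontrivial normal subgroups never commute.

Suppose that $\Xi_1\ne\Xi_2$. By the first fact neither contains the other, and the image of $\Xi_2$ in $\Gamma/\Xi_1$ has finite index. The second fact, applied in $\Gamma/\Xi_1$, gives $K\subset\Xi_1$. Applied in $\Xi_1$ to $K$ and $\Xi_1\cap\Xi_2$, it gives $\Xi_1\cap\Xi_2=1$. Then $\Xi_2$ centralizes $\Xi_1$, so the first monodromy has finite image. This is a contradiction.

Hence $\Xi_1=\Xi_2$. A fibre of one fibration then maps to the base of the other trivially on $\pi_1$, so the two fibrations coincide. We get an isomorphism $\mathcal B_i(\Sigma)\cong\mathcal B_{i'}(\Sigma')$. Now forget the cone points of order $2$ and apply Proposition 2.5. ∎

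## 4. The theorem, and its consequences

*Proof of Theorem 1.1.* Let $M_i$ be the set of isomorphism classes of the surfaces $S(i,\Sigma,\varepsilon)$, and let $S$ be any one of these surfaces. By Lemma 3.5, the $M_i$ are pairwise disjoint.

*Step I. The Galois action.*

The family $X\to\mathcal Z$ and the involution $\iota$ are defined over $\mathbb Q$. The curve $\mathcal B_t$ is defined over $\mathbb Q(t)$, and $\sigma(t_i)=t_{\sigma\circ i}$. Hence $M_i^\sigma=M_{\sigma\circ i}$. In particular $\bigcup M_i$ is stable under complex conjugation, and Proposition 3.4 gives $M(S)\subset\bigcup M_i$.

*Step II. Each $M_i$ is irreducible.*

For $d=0$, the set $M_i$ is the single surface $\mathcal B_i\times_{\mathcal Z}X$, which is defined over $i(A)$.

For $d>0$, the pairs $(\Sigma,\varepsilon)$ form a finite étale covering $H_i$ of a Zariski open subset of $\mathrm{Sym}^{2d}\bar B_i$. Moving one branch point along a loop changes $\varepsilon$ by the Poincaré dual of that loop in $H^1(\bar B_i,\mathbb Z/2)$. So $H_i$ is connected. It is smooth, and $M_i$ is its image in the moduli space.

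*Step III. All our surfaces are diffeomorphic.*

Take the family of Proposition 2.6, and carry $\Sigma$ and $\varepsilon$ along it. Definition 3.2 makes sense for this $C^\infty$ family. It yields a $5$-manifold with a proper submersion to $[0,1]$, whose end fibres belong to $M_i$ and $M_{i'}$. By Ehresmann's theorem they are orientedly diffeomorphic.

On the $5$-manifold we have two oriented plane bundles: the tangent bundle along the fibres of $X\to\mathcal Z$, and the pull-back of the tangent bundles of the base orbifolds. The sum of their Euler classes restricts to $c_1$ at both ends. So the diffeomorphism preserves the canonical class.

Together with Steps I and II, this proves 1), and shows that $M(S)=\bigcup M_i$.

*Step IV. The $M_i$ are the connected components.*

For $d=0$ this is clear. The surfaces are rigid because $M(S)$ is finite, so 4) holds.

For $d>0$, consider a small deformation of one of our surfaces, and pass to the coverings $Y$ used in Proposition 3.4. The base curve of $Y$ is the image of $Y$ in the quotient of its Albanese variety defined by $\pi_1(Y)\to\Delta_0$. So these curves, with their action of $\Delta/\Delta_0$, vary continuously. The same then holds for the base orbifolds, and for the orbifolds obtained by forgetting the cone points of order $2$.

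The latter belong to the finite set of the $\mathcal B_i$, which are pairwise nonisomorphic. Hence $i$ is locally constant on $M(S)$. This proves 2).

*Step V. Dimension and Kodaira dimension.*

Let $d>0$. By Lemma 3.5, the map $H_i\to\mathrm{Sym}^{2d}\bar B_i$ is constant on the fibres of $H_i\to M_i$. So $\dim M_i=2d$, and there is a dominant rational map from $M_i$ to $\mathrm{Sym}^{2d}\bar B_i$.

The covering $\bar B_i\to\mathbb P^1$ is totally ramified over $\psi^{-1}(t_i)$, which has at least four points. By Hurwitz's formula, the genus of $\bar B_i$ is at least $n-1>2d$. So this symmetric product is of general type, and hence so is $M_i$. This proves 3).

Finally, $e(S)$ is the product of the Euler number of the fibre and the orbifold Euler number of the base, and it tends to infinity with $n$. Since $S$ is aspherical, we obtain infinitely many fundamental groups. ∎

*Proof of Corollary 1.2.* Take $d=0$.

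For 1), take $A=\mathbb Q^a\times\mathbb Q(\sqrt{-1})^b$.

For 2), take for $A$ a subfield of $\bar{\mathbb Q}$ of finite degree which $\sigma$ does not fix pointwise, and for $i$ its inclusion.

For 3), take $A=\mathbb Q(\sqrt{-1})$, so that $M(S)=\{S,\bar S\}$ with $S\not\cong\bar S$. Compose the diffeomorphism $S\to\bar S$ given by Theorem 1.1 with the identity map $\bar S\to S$. The latter preserves the orientation and changes the sign of the canonical class. ∎
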